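\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{Point sources and a Cameron--Martin theorem\\
for the critical stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textbf{Abstract}\quad The critical two-dimensional stochastic heat flow is
equipped with a point source, which is either at rest or moves as a Brownian
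motion. The resulting law is equivalent to that of the flow without source if
the source diffuses exactly as fast as heat, and is singular to it otherwise.
Size-biasing the flow amounts to inserting such a source along the polymer path,
and this property characterizes the stochastic heat flow.
\end{quote}

{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Motivation and background}

Dimension two is critical for the heat equation with multiplicative space-time
white noise $\xi$,
\begin{equation}\label{SHE}
\partial_t u=\tfrac12\Delta u+\sqrt{\beta}\,\xi\,u .
\end{equation}
Bertini and Cancrini \cite{BC} found that second moments have a non-trivial limit
if $\xi$ is smoothed on scale $\eps$ and $\beta$ is tuned in a narrow window
around $2\pi/|\log\eps|$. The limiting random object is the \emph{critical
stochastic heat flow} $Z$. Caravenna, Sun and Zygouras \cite{CSZ} constructed it
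from lattice polymers. Tsai \cite{Tsai} characterized it by its first four
moments, and so obtained convergence of the smoothed equation as well.

For multiplicative models driven by a Gaussian noise, a basic tool is the
Cameron--Martin formula. It says that weighting the law of the noise by the total
mass has the same effect as adding a deterministic function, centered at a random
point or path. For Gaussian multiplicative chaos, this can even serve as the
definition; see Shamov \cite{Sh}. For polymers, the size-biased environment is
the original one with an attractive potential along an independent path; see
Birkner \cite{Bi}.

For $Z$ this tool is lost. The flow is not a Gaussian multiplicative chaos
\cite{CSZ2}, and it is a black noise \cite{GT}, so no white noise remains that
could be shifted. Accordingly, the size-biasing arguments of \cite{BCT,BTZ} are
carried out on the lattice, and only the resulting estimates are passed to the
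limit. Clark and Tsai \cite{CT} showed that the parameter of $Z$ can be raised by
a conditional Gaussian chaos, but this uses an additional noise. The problem
remains to find out \emph{what replaces the Cameron--Martin shift for $Z$, which
shifts preserve the null sets of its law, and whether the resulting formula
determines $Z$}.

Our answer is that the shifts are replaced by \emph{point sources}. Planar
Brownian motion misses a given point. Still, a potential well of logarithmically
small total mass may leave a trace when it shrinks to that point \cite{AGHH}. The
corresponding heat kernel was computed in \cite{ABD}, and sources moving along
smooth curves in $\R^3$ were studied in \cite{DFT2}. Fleischmann and Mueller
\cite{FM} combined a source at rest with branching noise by means of a Trotter
product. We also use a product formula. In our situation, however, the source may
follow a rough path, and the noise needs a renormalization of the same order as
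the source.

\subsection{Sketch of results}

Let $B$ be a planar Brownian motion independent of $Z$, let $D\ge0$, and put
$Y:=\sqrt D\,B$. We give a meaning to the formal equation
\begin{equation}\label{formal}
\partial_t u=\tfrac12\Delta u+\sqrt{\beta}\,\xi\,u+\delta^{(\alpha)}_{Y_t}u .
\end{equation}
Here $\alpha\in\R$ is the strength of the source, and $\theta\in\R$ will denote
the position of $\beta$ in the critical window. Precise versions of the following
statements are Theorems \ref{T.ex}, \ref{T.palm}, \ref{T.dich} and \ref{T.char}.

\begin{theorem}[\textbf{Cameron--Martin theorem for $Z$}]\label{T.0}
Let $\alpha,\theta\in\R$ and $D\ge0$, and fix a bounded time interval.
\begin{itemize}
\item[\rm(a)] The regularizations of \eqref{formal} converge in law to a limit
$Z^Y\ge Z$, which is a measurable function of $Z$ and $Y$.
\item[\rm(b)] Weight the law of $Z$ by its mass, and sample a polymer path. The
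resulting pair is distributed as $(Z^B,B)$, with $D=1$ and $\alpha=\theta$.
\item[\rm(c)] The laws of $Z^Y$ and $Z$ are equivalent if $D=1$, and mutually
singular if $D\ne1$.
\item[\rm(d)] Among flows whose mean is the heat kernel, the size-biasing rule in
{\rm(b)} holds only for $Z$.
\end{itemize}
\end{theorem}

In (c) the path $Y$ is not observed. Thus a source of arbitrarily large strength
can be hidden in the flow if $D=1$, whereas for any other diffusivity even a very
weak source is detected with certainty. In (d) nothing is assumed about moments
beyond the first.

\begin{remark}[\textbf{Open problem}]
We treat only sources at rest and Brownian sources. We do not know how to
describe all random trajectories along which a source can be hidden.
\hfill$\Diamond$
\end{remark}

\subsection{Outline}

Section \ref{S.op} deals with many-particle operators whose pair potentials
shrink on unrelated scales. In Section \ref{S.con} these are used to approximate
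the solution of \eqref{formal} by Trotter products of the flow without source,
which yields $Z^Y$. Section \ref{S.det} provides a statistic which detects the
source if $D\neq1$. The remaining parts of Theorem \ref{T.0} are proved in
Section \ref{S.CM}. All facts about $Z$ that we take from the literature are
collected in Theorem \ref{T.known}.

\section{Point interactions on several scales}\label{S.op}

The goal of this section is Proposition \ref{P.op}. For potentials which shrink
on one common scale, results of this kind are due to Gu, Quastel and Tsai
\cite{GQT} and to Griesemer and Hofacker \cite{GH}, following \cite{DFT,DR}. We
use the same resolvent method. Since we need independent scales, we include the
proof.

\subsection{Preliminaries: critical couplings}

We write $p_t$ for the kernel of $\ee^{t\Delta/2}$ on $\R^2$, $C_c$ for the
continuous functions on $\R^2$ with compact support, $C_c^+$ for the non-negative
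ones, and $|m|$ for the total mass of a measure $m$. Spaces of Radon measures
carry the vague topology. The positive constants $c,C$ may vary from line to
line.

A \emph{profile} is a probability density $U\in C_c^+$, and
$U_\eps:=\eps^{-2}U(\cdot/\eps)$. With Euler's constant $\gamma_{\rm E}$ and
$A>0$, put
\[
c(A,U):=2\gamma_{\rm E}+\iint U(u)U(u')\log\frac{|u-u'|^2}{2A}\,\dd u\,\dd u'.
\]

\begin{definition}[\textbf{Critical coupling}]
Numbers $g_\eps>0$ are called \emph{$(A,U,\alpha)$-critical} if
\begin{equation}\label{crit}
2\pi A/g_\eps=\log\eps^{-2}-\alpha-c(A,U)+o(1)\qquad\text{as }\eps\downarrow0 .
\end{equation}
\end{definition}

\subsection{Convergence of the semigroups}

Let $a_\sigma\in\R^m$, $\sigma\in\Sigma$, be finitely many non-zero vectors, no
two of them proportional. For $x\in(\R^2)^m$ write
$a\cdot x:=\sum_ia_ix_i\in\R^2$. For each $\sigma$ take a profile $U^\sigma$, a
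scale $\eps_\sigma$, and an $(|a_\sigma|^2,U^\sigma,\alpha_\sigma)$-critical
coupling $g_\sigma$, evaluated at $\eps_\sigma$. On $L^2(\R^{2m})$ consider
\[
\cL_\eps:=\tfrac12\Delta+\sum_{\sigma\in\Sigma}W_\sigma,\qquad
W_\sigma(x):=g_\sigma\,U^\sigma_{\eps_\sigma}(a_\sigma\cdot x).
\]

\begin{prop}[\textbf{Independent scales}]\label{P.op}
There are $\lambda<\infty$ and a self-adjoint operator $\cL_\Sigma\le\lambda$,
depending only on the $a_\sigma$ and $\alpha_\sigma$, with the following
properties. If $\max_\sigma\eps_\sigma$ is small, then $\cL_\eps\le\lambda$. As
$\max_\sigma\eps_\sigma\to0$, we have $\ee^{t\cL_\eps}\to\ee^{t\cL_\Sigma}$
strongly, for each $t\ge0$.
\end{prop}

\begin{proof}
Replacing $(a,U,g)$ by $(a/\sqrt A,\,AU(\sqrt A\,\cdot),\,g/A)$, where $A=|a|^2$,
preserves both the potential and \eqref{crit}. So assume $|a_\sigma|=1$. Write
$x=a_\sigma\otimes r+y$ with $r\in\R^2$ and
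$y\in H_\sigma:=\{a_\sigma\cdot x=0\}$. Let $w=(k,q)$ be the Fourier variable
dual to $(r,y)$. With $v_\sigma:=\sqrt{U^\sigma}$, define
$T_\sigma:L^2(\R^{2m})\to L^2(\R^2\times H_\sigma)$ by
\[
T_\sigma f(u,y):=v_\sigma(u)\,f(a_\sigma\otimes\eps_\sigma u+y).
\]
Then $W_\sigma=g_\sigma T_\sigma^*T_\sigma$. Put $G:=(\lambda-\frac12\Delta)^{-1}$
and
$\Lambda_{\sigma\sigma'}:=g_\sigma^{-1}\mathbf 1_{\sigma=\sigma'}-T_\sigma GT_{\sigma'}^*$.
Whenever the operator matrix $\Lambda$ has a bounded inverse,
\begin{equation}\label{res}
(\lambda-\cL_\eps)^{-1}
=G+\sum_{\sigma,\sigma'}(T_\sigma G)^*(\Lambda^{-1})_{\sigma\sigma'}T_{\sigma'}G .
\end{equation}

\noindent$1^\circ$ (\emph{Outer factors}). For fixed $q$, the operator
$T_\sigma G$ has the kernel
\[
(2\pi)^{-1}v_\sigma(u)\,\ee^{i\eps_\sigma u\cdot k}\big/\big(\lambda+|w|^2/2\big).
\]
This converges in $L^2(\dd u\,\dd k)$, uniformly in $q$. Hence $T_\sigma G$
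converges in norm to $f\mapsto v_\sigma\otimes(Gf)|_{H_\sigma}$.

\medskip\noindent$2^\circ$ (\emph{Off-diagonal entries}). The Fourier transform
of $T_\sigma^*f$ is
\[
(2\pi)^{-1}\int v_\sigma(u)\,\ee^{-i\eps_\sigma u\cdot k}\hat f(u,q)\,\dd u .
\]
It converges pointwise, and its modulus is at most
$F(q):=\|\hat f(\cdot,q)\|_2$. Note that $\|F\|_2=\|f\|_2$.

Let $\sigma\ne\sigma'$. In the plane spanned by $a_\sigma$ and $a_{\sigma'}$,
choose unit vectors $b\perp a_\sigma$ and $b'\perp a_{\sigma'}$. Put
$k_1:=b\cdot w$ and $k_2:=b'\cdot w$, and let $z$ be the component of $w$ in
$H_\sigma\cap H_{\sigma'}$. These are linear coordinates for $w$. The projections
of $w$ to $H_\sigma$ and $H_{\sigma'}$ are $(k_1,z)$ and $(k_2,z)$, and
$2|w|^2\ge|k_1|^2+|k_2|^2$. Therefore
\[
|\langle T_\sigma^*f,GT_{\sigma'}^*f'\rangle|
\le C\int\frac{F(k_1,z)F'(k_2,z)}{|k_1|^2+|k_2|^2}\,\dd k_1\dd k_2\dd z
\le C_0\|f\|_2\|f'\|_2 ,
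\]
by Schur's test with the function $|k|^{-1}$. The constant $C_0$ depends only on
the vectors $a_\sigma$.

For fixed $f'$, the Fourier representation of $T_\sigma GT_{\sigma'}^*f'$ is
$v_\sigma(u)$ times an integral over $k$. Its integrand converges pointwise and
is dominated by $CF'(k_2,z)/|w|^2$. By the last display, the $k$-integral of this
majorant is in $L^2(\dd q)$. Applying dominated convergence twice, we see that
$\Lambda_{\sigma\sigma'}$ converges strongly. The limit has the form
$|v_\sigma\rangle\langle v_{\sigma'}|\otimes O_{\sigma\sigma'}$, where
$O_{\sigma\sigma'}$ does not depend on the profiles.

\medskip\noindent$3^\circ$ (\emph{Diagonal entries}). Drop the index $\sigma$.
For fixed $q$, put $\mu:=\lambda+|q|^2/2$. Then $TGT^*$ acts on $L^2(\dd u)$ with
kernel $\pi^{-1}v(u)K_0(\eps\sqrt{2\mu}\,|u-u'|)v(u')$, where $K_0$ is the
Macdonald function. As an operator, this decreases in $\mu$.

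Let $\Pi:=|v\rangle\langle v|$, and let $S$ be the Hilbert--Schmidt operator with
kernel $v(u)[2\gamma_{\rm E}+\log(|u-u'|^2/2)]v(u')$. From \eqref{crit} and
$K_0(z)=-\log(z/2)-\gamma_{\rm E}+o(1)$, the fiber of
$2\pi\Lambda_{\sigma\sigma}$ at fixed $\mu$ equals
\[
(\log\eps^{-2})(1-\Pi)+(\log\mu)\Pi-\alpha-c(1,U)+S+o(1),
\]
with an error small in norm. Since $\langle v,Sv\rangle=c(1,U)$, the $\Pi$-block
tends to $\log\mu-\alpha$. The complementary block tends to $+\infty$, and the
mixed blocks stay bounded. For $\mu>\ee^\alpha$, the bottom of the spectrum thus
tends to $\log\mu-\alpha$, and the inverse tends to $\Pi/(\log\mu-\alpha)$.

By monotonicity in $\mu$, we have
$2\pi\Lambda_{\sigma\sigma}\ge\log\lambda-\alpha-1$ for small $\eps$. For large
$\lambda$ it follows that $\Lambda_{\sigma\sigma}^{-1}$ converges strongly to
$2\pi\Pi/(\log(\lambda+|q|^2/2)-\alpha)$.

\medskip\noindent$4^\circ$ (\emph{Conclusion}). Choose $\lambda$ with
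$\log\lambda-\alpha_\sigma-1\ge4\pi|\Sigma|C_0$ for all $\sigma$. Then $\Lambda$
is positive. The Neumann series for $\Lambda^{-1}$ around the diagonal converges
uniformly, and each of its terms converges strongly. So \eqref{res} is a positive
operator, which gives $\cL_\eps\le\lambda$, and it has a strong limit which does
not depend on the profiles. This limit is self-adjoint and at least $G$, hence
injective. It is therefore of the form $(\lambda-\cL_\Sigma)^{-1}$. Strong
resolvent convergence and the common upper bound give convergence of the
semigroups.
\end{proof}

\begin{cor}[\textbf{Shrinking in two stages}]\label{C.two}
Let $\Sigma'\subset\Sigma$. The semigroup generated by
$\cL_{\Sigma'}+\sum_{\sigma\notin\Sigma'}W_\sigma$ converges strongly to
$\ee^{t\cL_\Sigma}$ as the remaining scales tend to $0$.
\end{cor}

\begin{proof}
Fix the scales with $\sigma\notin\Sigma'$, so that these potentials are a bounded
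perturbation. By Dyson's series and Proposition \ref{P.op} for $\Sigma'$, the
semigroup in question is the strong limit of $\ee^{t\cL_\eps}$ as the other
scales tend to $0$. The iterated limit then equals the joint limit.
\end{proof}

\subsection{A single interaction}

Let $\Sigma$ consist of one vector $a$, with parameter $\alpha$. The function
$j_\alpha(t):=\int_0^\infty t^{v-1}\ee^{\alpha v}\,\Gamma(v)^{-1}\dd v$ has
Laplace transform $1/(\log\lambda-\alpha)$. Inverting the limit of \eqref{res},
we find that $\ee^{t\cL_\Sigma}$ is the free heat semigroup in $y$, while in
$r=a\cdot x/|a|$ it has the kernel (compare \cite{ABD})
\begin{equation}\label{Pa}
P^\alpha_t(r,r')=p_t(r-r')
+2\pi\iint_{0<u<u'<t}p_u(r)\,j_\alpha(u'-u)\,p_{t-u'}(r')\,\dd u\,\dd u' .
\end{equation}
The integral of the second term over $r$ and $r'$ is $2\pi\varpi_\alpha(t)$,
where
\begin{equation}\label{varpi}
\varpi_\alpha(t):=\int_0^\infty\frac{t^{v+1}\ee^{\alpha v}}{\Gamma(v+2)}\,\dd v
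\;\sim\;\frac{t}{\log(1/t)}\qquad\text{as }t\downarrow0 .
\end{equation}
After normalization, this term is a mixture of centered Gaussian densities with
variances at most $t$.

\section{Construction of $Z^Y$}\label{S.con}

The solutions of the smoothed equation converge only in law. Nevertheless, in
mean square the solution with a source is close to a fixed continuous functional
of the solution without it (Lemma \ref{L.trot}). This gives the existence Theorem
\ref{T.ex}.

\subsection{The regularized equation}

Fix a smooth even profile $\rho$. Put $R:=\rho*\rho$ and
$\xi_\eps:=\rho_\eps*\xi$, with convolution in space. The coupling
\[
\beta_\eps(\theta):=\frac{2\pi}{|\log\eps|}
+\frac{\pi\,(\theta+c(2,R))}{|\log\eps|^2}
\]
is $(2,R,\theta)$-critical. We write $\beta=\beta_\eps(\theta)$. For a continuous
path $\omega$ let
\[
M^\eps_{s,t}(\omega):=\exp\Big(\sqrt\beta\int_s^t\xi_\eps(r,\omega_r)\,\dd r
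-\tfrac12\beta R_\eps(0)(t-s)\Big).
\]
Let $\mathrm E_{s,x}$ refer to a Brownian path $\omega$ with $\omega_s=x$. For a
measure $Z$ on $\R^2\times\R^2$, write
$Z(\varphi,\psi):=\int\varphi\otimes\psi\,\dd Z$. The fundamental solution of the
smoothed equation \eqref{SHE} is the random measure
\begin{equation}\label{FK}
Z^\eps_{s,t}(\varphi,\psi):=\int\dd x\,\varphi(x)\,
\mathrm E_{s,x}\big[M^\eps_{s,t}(\omega)\,\psi(\omega_t)\big].
\end{equation}

By a \emph{flow} we mean a family $(Z_{s,t})_{s\le t}$ of random Radon measures
on $\R^2\times\R^2$ which satisfies the first three axioms of \cite{Tsai}. That
is, it is continuous in $(s,t)$; its members on non-overlapping intervals are
independent; and joining $Z_{s,t}$ to $Z_{t,u}$ through an approximate identity
gives $Z_{s,u}$ in the limit, vaguely in probability.

\begin{theorem}[\textbf{Known facts}]\label{T.known}\
\begin{itemize}
\item[\rm(a)] {\rm\cite{Tsai}} As $\eps\downarrow0$, the process $Z^\eps$
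converges in law to a flow $Z$, the stochastic heat flow with parameter $\theta$.
\item[\rm(b)] {\rm\cite{Tsai}} A flow whose first four moment measures agree with
those of $Z_{s,t}$, for all $s<t$, has the law of $Z$.
\item[\rm(c)] {\rm\cite{CT}} If $s<t$ and $\varphi,\psi\in C_c^+$ are non-zero,
then $Z_{s,t}(\varphi,\psi)>0$ a.s.
\end{itemize}
\end{theorem}

\begin{hypothesis}[\textbf{The source}]\label{H}
Fix $T>0$, $D\ge0$ and $\alpha,\theta\in\R$. Let $B$ be a standard planar
Brownian motion with $B_{-1}=0$, independent of $\xi$ and of $Z$, and let
$Y:=\sqrt D\,B$. Let $U$ be a profile, let $g_\delta$ be
$(1+D,U,\alpha)$-critical, and put $W_\delta:=g_\delta U_\delta$.
\hfill$\Diamond$
\end{hypothesis}

This hypothesis is in force from now on, and times range over $[0,T]$. We start
$B$ at time $-1$ only to give $B_s$ a density, namely $p_{1+s}$.

Define $Z^{\eps,\delta}_{s,t}$ by inserting the factor
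$\exp\int_s^tW_\delta(\omega_r-Y_r)\,\dd r$ into the expectation in \eqref{FK}.
This is the regularization of \eqref{formal}. Integrating out $\xi$ and $B$ gives
\begin{equation}\label{mom}
\E\Big[\varphi_0(B_s)\psi_0(B_t)\prod_{i=1}^n
Z^{\eps,\delta}_{s,t}(\varphi_i,\psi_i)\Big]
=\Big\langle(\varphi_0p_{1+s})\otimes\bigotimes_{i=1}^n\varphi_i,\
\ee^{(t-s)\cL}\bigotimes_{i=0}^n\psi_i\Big\rangle,
\end{equation}
where, in the variables $x_0,\dots,x_n$,
\begin{equation}\label{gen}
\cL=\tfrac12\Delta+\beta\sum_{1\le i<j\le n}R_\eps(x_i-x_j)
+\sum_{i=1}^nW_\delta(x_i-\sqrt D\,x_0).
\end{equation}
Proposition \ref{P.op} applies to this operator, also for $D=0$. We call the
limit $\cL_n^Y$.

If the variable $x_0$ and the source are omitted, we call the limit $\cL_n$. All
moments of $Z^\eps_{s,t}(\varphi,\psi)$ stay bounded as $\eps\downarrow0$.
Therefore the $n$-th moment measure of $Z_{s,t}$ is the kernel of
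$\ee^{(t-s)\cL_n}$. Comparing the vectors $a_\sigma$ and the parameters, we see
that
\begin{equation}\label{key}
\cL_n^Y=\cL_{n+1}\qquad\text{if }D=1\text{ and }\alpha=\theta .
\end{equation}

\subsection{A product formula}

Fix $\vartheta\in C_c$ with $0\le\vartheta\le\vartheta(0)=1$. The kernels
$k_\eta(y,y'):=\vartheta(\eta y)\rho_\eta(y-y')$ are continuous and compactly
supported. As operators on $L^2(\R^2)$ they are contractions, and they tend
strongly to the identity as $\eta\downarrow0$.

Fix $s<t$ and a triple $\iota=(\delta,N,\eta)$. Put $\tau:=(t-s)/N$,
$t_j:=s+j\tau$, and
\[
\cK_j(y,y'):=\exp\big(\tau W_\delta(y-Y_{t_j})\big)\,k_\eta(y,y').
\]
For any family $Z$ of Radon measures and $\varphi,\psi\in C_c$, set
\begin{multline}\label{J}
J_\iota(Z,Y;\varphi,\psi):=
\int\varphi(x_1)\prod_{j=1}^{N-1}\cK_j(y_j,x_{j+1})\,(\cK_N\psi)(y_N)\\
\times\prod_{j=1}^NZ_{t_{j-1},t_j}(\dd x_j,\dd y_j).
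\end{multline}
In other words, we alternate between the flow $Z$ and mass creation near $Y$. The
integrand is continuous with compact support, so $J_\iota$ is a continuous
function of $(Z,Y)$. We write $\Lim a_\iota=a$ if
\[
\limsup_{\delta\downarrow0}\ \limsup_{N\uparrow\infty}\ \limsup_{\eta\downarrow0}\
|a_\iota-a|=0 .
\]
Finally, put $\chi(x):=\ee^{-|x|^2}$ and $\|X\|_\chi^2:=\E[\chi(B_t)X^2]$.

\begin{lemma}[\textbf{Trotter approximation}]\label{L.trot}
The limit
\[
e(\iota):=\lim_{\eps,\delta'\downarrow0}
\big\|Z^{\eps,\delta'}_{s,t}(\varphi,\psi)-J_\iota(Z^\eps,Y;\varphi,\psi)\big\|_\chi
\]
exists, and $\Lim e(\iota)=0$. This remains true if $Z^{\eps,\delta'}$ is built
from another profile and another critical coupling with the same $\alpha$.
\end{lemma}

\begin{proof}
Expand the square. The noise is independent on the intervals $[t_{j-1},t_j]$, and
$B$ is Markov. Hence the cross term equals
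\[
\Big\langle p_{1+s}\otimes\varphi\otimes\varphi,\
\big(\ee^{\tau\cL'}\,\ee^{\tau W_\delta(x_2-\sqrt Dx_0)}\,k_\eta^{(2)}\big)^N\,
\chi\otimes\psi\otimes\psi\Big\rangle .
\]
Here $k_\eta^{(2)}$ acts on $x_2$, and
$\cL'=\frac12\Delta+\beta R_\eps(x_1-x_2)+W_{\delta'}(x_1-\sqrt Dx_0)$.

We take four limits in turn. As $\eps,\delta'\downarrow0$, Proposition \ref{P.op}
replaces $\cL'$ by its limit $\cL''$. As $\eta\downarrow0$, the factors
$k_\eta^{(2)}$ disappear. As $N\uparrow\infty$, Trotter's formula for a bounded
perturbation gives the semigroup of $\cL''+W_\delta(x_2-\sqrt Dx_0)$. As
$\delta\downarrow0$, Corollary \ref{C.two} gives
\[
\big\langle p_{1+s}\otimes\varphi\otimes\varphi,\
\ee^{(t-s)\cL_2^Y}\chi\otimes\psi\otimes\psi\big\rangle .
\]
The two squares have the same form. In one of them both source potentials belong
to the generator. In the other, both appear as separate factors, each with its
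own $k_\eta$. The same four steps lead to the same limit in both cases.
\end{proof}

These steps apply equally to a product of $n$ factors $J_\iota$. For fixed
$\iota$, all moments are bounded as $\eps\downarrow0$, so $Z^\eps$ may be
replaced by $Z$ in the first limit. For $\varphi_i,\psi_i\in C_c^+$ we obtain
\begin{multline}\label{Jmom}
\Lim\E\Big[\varphi_0(B_s)\psi_0(B_t)\prod_{i=1}^nJ_\iota(Z,Y;\varphi_i,\psi_i)\Big]\\
=\Big\langle(\varphi_0p_{1+s})\otimes\bigotimes_{i=1}^n\varphi_i,\
\ee^{(t-s)\cL_n^Y}\bigotimes_{i=0}^n\psi_i\Big\rangle .
\end{multline}

\subsection{Passage to the limit}

\begin{theorem}[\textbf{Existence of $Z^Y$}]\label{T.ex}
There are random Radon measures $Z^Y_{s,t}$, $0\le s<t\le T$, each a measurable
function of the restrictions of $Z$ and $Y$ to $[s,t]$, with the following
properties.
\begin{itemize}
\item[\rm(a)] As $\eps,\delta\downarrow0$, at arbitrary relative speed,
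$(B,Z^\eps,Z^{\eps,\delta})$ converges in law to $(B,Z,Z^Y)$, jointly for any
finite set of pairs $(s,t)$.
\item[\rm(b)] For $\varphi,\psi\in C_c$,
$\ \Lim\|Z^Y_{s,t}(\varphi,\psi)-J_\iota(Z,Y;\varphi,\psi)\|_\chi=0$. Moreover,
$Z^Y$ depends on $U$ and $g_\delta$ only through $\alpha$.
\item[\rm(c)] $Z^Y_{s,t}\ge Z_{s,t}$, and \eqref{mom} holds for $Z^Y$ with
$\cL=\cL_n^Y$. In particular, if $D=0$, then $\E Z^Y_{s,t}$ has density
$P^\alpha_{t-s}$.
\item[\rm(d)] Fix $h>0$. For each block $[jh,(j+1)h]\subset[0,T]$, form the
triple consisting of the increments of $B$ on the block and of the measures
$Z_{jh,(j+1)h}$ and $Z^Y_{jh,(j+1)h}$, translated by $-Y_{jh}$ in both variables.
These triples are i.i.d.\ and independent of $B_0$.
\end{itemize}
\end{theorem}

\begin{proof}
$1^\circ$ (\emph{Fixed test functions}). By Theorem \ref{T.known}(a), continuity
of $J_\iota$, and Fatou's lemma,
\[
\|J_\iota(Z,Y;\varphi,\psi)-J_{\iota'}(Z,Y;\varphi,\psi)\|_\chi
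\le e(\iota)+e(\iota').
\]
Along a sequence with $e(\iota')\to0$ we get a limit $X_{\varphi,\psi}$. It is a
function of $Z$ and $Y$ on $[s,t]$, and
$\|X_{\varphi,\psi}-J_\iota(Z,Y;\varphi,\psi)\|_\chi\le e(\iota)$.

For every $X$ and $r>0$ we have
$\E[1\wedge|X|]\le\mathbf P(\chi(B_t)<r)+r^{-1/2}\|X\|_\chi$. So, with errors
small in probability, we may replace $Z^{\eps,\delta}_{s,t}(\varphi,\psi)$ by
$J_\iota(Z^\eps,Y;\varphi,\psi)$, and $X_{\varphi,\psi}$ by
$J_\iota(Z,Y;\varphi,\psi)$. Consequently $Z^{\eps,\delta}_{s,t}(\varphi,\psi)$
converges in law to $X_{\varphi,\psi}$. This holds jointly with $(B,Z^\eps)$, and
jointly for finitely many $s,t,\varphi,\psi$.

\medskip\noindent$2^\circ$ (\emph{Random measures}). By $1^\circ$, the measures
$Z^{\eps,\delta}_{s,t}$ are tight. Every joint limit point $(B,Z,\widetilde Z)$
satisfies $\widetilde Z(\varphi,\psi)=X_{\varphi,\psi}$ a.s. Countably many
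functions $\varphi\otimes\psi$ determine a Radon measure. So $\widetilde Z$ is a
measurable function of $Z$ and $Y$, the same for all limit points. This defines
$Z^Y_{s,t}$ and proves (a) and the first part of (b). The second part of (b)
follows from the last sentence of Lemma \ref{L.trot}.

\medskip\noindent$3^\circ$ (\emph{Remaining properties}). The inequality
$Z^{\eps,\delta}\ge Z^\eps$ passes to the limit. So does \eqref{mom}, since the
moments of order $2n$ are bounded. Given $B$, the noises
$\xi(jh+\cdot\,,Y_{jh}+\cdot)$ on $[0,h]\times\R^2$ are independent white noises.
This proves (d) for the regularized equation, and (a) carries it to the limit.
\end{proof}

\subsection{Mass created in a short time}

Let $0<h\le T\wedge1$. Consider the non-negative measure
$\nu:=Z^Y_{0,h}-Z_{0,h}$ in the variables $(x,x')$, and put
\begin{gather*}
d(x,x'):=|x-Y_0|+|x'-Y_h|+|B_h-B_0|,\\
w_h:=2\pi(1+D)\,\varpi_\alpha(h),\qquad c_h:=4\pi\,\varpi_\theta(h).
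\end{gather*}

\begin{lemma}[\textbf{Short time estimates}]\label{L.short}
With constants independent of $h$:
\begin{itemize}
\item[\rm(a)] $\E|\nu|=w_h$, and $\E\,\nu(d\ge z\sqrt h)\le Cw_h\ee^{-cz^2}$ for
$z\ge0$.
\item[\rm(b)] $\E|\nu|^2\le Ch^2$.
\item[\rm(c)] The signed measure $\mu(\dd x):=Z_{0,h}(\dd x\times\R^2)-\dd x$ is
centered, and $\E\,\mu(f)^2\le c_h\|f\|_2^2$ for $f\in L^1\cap L^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Apply Theorem \ref{T.ex}(c) with $n=1$, and subtract the free kernel. What
remains is the second term of \eqref{Pa} in the variables
\[
r=(x-Y_0)/\sqrt{1+D},\qquad r'=(x'-Y_h)/\sqrt{1+D},
\]
times a free heat kernel in the orthogonal coordinate $y$. For fixed $B_0$ we
have $\dd x=(1+D)\,\dd r$, which gives the total mass $w_h$. The tail bound holds
because $r$, $r'$ and $y'-y$ have Gaussian tails on scale $\sqrt h$, and
$B_h-B_0$ is a linear combination of them.

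(b) For $b>0$, the variable $Z^Y_{0,h}(d\le b)$ is independent of $B_0$, by
Theorem \ref{T.ex}(d). Multiply its third power by
$\mathbf 1_{\{|B_0|\le b\}}/p_1(B_0)$ and use the moment formula with $n=3$. If
$f$ is the indicator of a centered disc of radius $Cb$, we get
\[
\pi b^2\,\E\big[Z^Y_{0,h}(d\le b)^3\big]
\le\big\langle f^{\otimes4},\ee^{h\cL^Y_3}f^{\otimes4}\big\rangle\le Cb^8 .
\]
Let $N_n:=\nu(n\sqrt h\le d<(n+1)\sqrt h)$. We have shown
$\E N_n^3\le Ch^3(n+1)^6$, and (a) gives $\E N_n\le Ch\ee^{-cn^2}$. Now use
$\E N_n^2\le(\E N_n\,\E N_n^3)^{1/2}$ and sum the $L^2$-norms over $n\ge0$.

(c) By the formula for the second moment of $Z$, the covariance of $\mu$ has the
non-negative density
$\int(P_h^\theta(r,r')-p_h(r-r'))\,\dd r'$, where $r=(x_1-x_2)/\sqrt2$. Its
integral over $x_1-x_2$ is $c_h$. Apply Young's inequality.
\end{proof}

\section{Detection of the source}\label{S.det}

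Throughout this section $D\ne1$. We construct a function of the flow which is
small without the source and large with it. It is a multilinear form in the
fluctuations of the flow on short time blocks. Forms of this type, with slowly
growing degree, were used by Berger and Lacoin \cite{BL} for a lattice
environment. Here the environment is not available, and the flow has to take its
place.

\subsection{A test statistic}

Put $\kappa:=(1+D^2)/2$. Then $(1+D)^2\kappa-(D+\kappa)^2=(1-D^2)^2/4>0$. So we
can fix $\gamma\in(0,\frac12)$ such that
\begin{equation}\label{gap}
a^2>b,\qquad\text{where}\quad
a:=(1-2\gamma)\frac{1+D}{D+\kappa},\quad b:=\frac{1-2\gamma}{\kappa}.
\end{equation}
For small $h$ set
\[
L:=\log(1/h),\qquad k:=\lceil(\log L)^2\rceil,\qquad
\cG:=h\mathbb N\cap[h^{1-\gamma},h^\gamma].
\]
By \eqref{varpi} and $\sum_{t\in\cG}h/t\sim(1-2\gamma)L$, as $h\downarrow0$,
\begin{equation}\label{ab}
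a_h:=\sum_{t\in\cG}\frac{w_h}{2\pi(D+\kappa)t}\to a,\qquad
b_h:=\sum_{t\in\cG}\frac{c_h}{4\pi\kappa t}\to b .
\end{equation}

A \emph{chain} is a sequence $\mathbf j=(j_0,\dots,j_k)$ of integers with
$0\le j_0<T/(2h)$ and with gaps $t_i:=(j_i-j_{i-1})h\in\cG$. For small $h$, all
its blocks lie in $[0,T]$. Put
\begin{gather*}
\Gamma_{\mathbf j}(x_0,\dots,x_k):=\chi(x_0)\prod_{i=1}^kp_{\kappa t_i}(x_i-x_{i-1}),\\
\mu_j(\dd x):=Z_{jh,(j+1)h}(\dd x\times\R^2)-\dd x,\qquad
X(Z):=\sum_{\mathbf j}\int\Gamma_{\mathbf j}\prod_{i=0}^k\mu_{j_i}(\dd x_i).
\end{gather*}
Define $X(Z^Y)$ by the same formula. In both cases the integrals converge
absolutely a.s. Indeed, given $B$ the blocks are independent, and each has as
intensity Lebesgue measure plus a finite measure.

We will use the following observation. Suppose that independent random signed
measures $\zeta_i$ satisfy $\E\,\zeta_i(f)^2\le\int f^2\,\dd\lambda_i$. Then,
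conditioning on all factors but one at a time,
\begin{equation}\label{tens}
\E\Big(\int\Gamma\,\dd\bigotimes_i\zeta_i\Big)^2
\le\int\Gamma^2\,\dd\bigotimes_i\lambda_i .
\end{equation}
Different chains give orthogonal terms in $X(Z)$, and
$\|p_{\kappa t}\|_2^2=1/(4\pi\kappa t)$. Thus Lemma \ref{L.short}(c) yields
\begin{equation}\label{null}
\E X(Z)^2\le c_h^{k+1}\sum_{\mathbf j}\|\Gamma_{\mathbf j}\|_2^2\le Cb_h^k/L .
\end{equation}

\subsection{Decomposition in the presence of the source}

Let $\nu_j$ be the first marginal of $Z^Y_{jh,(j+1)h}-Z_{jh,(j+1)h}$, and put
\[
m_j:=\E[\nu_j\mid B],\qquad q_j:=\E\big[\,|\nu_j|\,\nu_j\mid B\big],\qquad
\zeta_j:=\mu_j+\nu_j-m_j .
\]
By Theorem \ref{T.ex}(d), the $\zeta_j$ are independent and centered given $B$.
Since $\nu_j(f)^2\le|\nu_j|\,\nu_j(f^2)$,
\begin{equation}\label{cov}
\E[\zeta_j(f)^2\mid B]\le(1+\tfrac1k)\,c_h\int f^2\,\dd x+(1+k)\int f^2\,\dd q_j .
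\end{equation}
After translation by $-Y_{jh}$, the measures $m_j$ and $q_j$ are functions of the
increments of $B$ on block $j$. In particular, the pairs $(|m_j|,|q_j|)$ are
i.i.d. By Lemma \ref{L.short}(b),
\begin{equation}\label{mass}
\E|m_j|^2\le\E|q_j|\le Ch^2 .
\end{equation}

In $X(Z^Y)$, each factor is $\zeta_j+m_j$. Hence
\[
X(Z^Y)=\sum_{S\subset\{0,\dots,k\}}X_S ,
\]
where $X_S$ has the factor $\zeta_{j_i}$ at the positions $i\in S$, and the
factor $m_{j_i}$ at all other positions.

\begin{lemma}[\textbf{Fluctuating terms}]\label{L.fluct}
For small $h$,
\[
\E\Big(\sum_{S\ne\emptyset}X_S\Big)^2\le Cb_h^k/L+h^\gamma L^{Ck}.
\]
\end{lemma}

\begin{proof}
$1^\circ$ (\emph{Diagrams}). Fix $S\neq\emptyset$. Given $B$, terms with
different $(j_i)_{i\in S}$ are orthogonal. Apply \eqref{tens} and \eqref{cov},
and expand the square of the sum over the remaining positions. This bounds
$\E[X_S^2\mid B]$ by a sum over pairs of chains which coincide, in time and
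space, at the positions in $S$.

A position outside $S$ now carries two \emph{single} vertices, each with a
measure $m_j$. A position in $S$ carries one \emph{double} vertex, with measure
either $(1+\frac1k)c_h\,\dd x$ or $(1+k)q_j$. A choice of $S$ and of these
measures is called a diagram. There are at most $3^{k+1}$ diagrams, and all
integrands are non-negative.

By \eqref{null}, the diagram consisting only of double Lebesgue vertices is at
most $Cb_h^k/L$. It suffices to bound the expectation of each other diagram by
$h^\gamma L^{Ck}$, since factors $C^k$ can be absorbed into this expression. For
these diagrams we replace $\chi$ by $1$.

\medskip\noindent$2^\circ$ (\emph{Removing an end position}). Fix all times, and
integrate out the vertices at the first or the last position. A single vertex is
attached to the rest by one edge, with gap $t$, say. A double vertex is attached
by two edges, with gaps $t,t'\ge h$. Uniformly in the other space variables, the
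integral is at most
\[
C|m_j|/t,\qquad Ch/(t+t'),\qquad\text{or}\qquad Ck|q_j|/(tt'),
\]
according to the type of the vertex. This step can be repeated.

A time block carries either one double vertex or at most two single vertices. By
independence and \eqref{mass}, in the expectation each $|m_j|$ may therefore be
replaced by $Ch$, and each $|q_j|$ by $Ch^2$. Every removed vertex then
contributes at most $Ckh/t$. Summed over its time, this is at most $CkL$.

\medskip\noindent$3^\circ$ (\emph{What remains}). If $S=\{0,\dots,k\}$, some
vertex carries a measure $q_j$. Remove all the others, working from both ends.
The remaining vertex has at most $T/h$ possible times, so it contributes at most
$Ckh$.

Otherwise there are two adjacent positions, exactly one of which is in $S$.
Remove all the others. We are left with a double vertex joined to two single
vertices, with gaps $t,t'\in\cG$. For either type of the double vertex, the
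expected integral is at most $Ckh^3/\sqrt{tt'}$. We have
$\sum_{t\in\cG}h/\sqrt t\le2h^{\gamma/2}$. So the sum over $t$, $t'$ and the time
of the double vertex is at most $Ckh^\gamma$.

In both cases at most $2k$ vertices were removed, and the claim follows.
\end{proof}

Let $\chi_*>0$ be the minimum of $\chi$ on the closed $1$-neighborhood of
$Y([0,T])$.

\begin{lemma}[\textbf{The signal}]\label{L.signal}
There is a $c>0$ such that
$\mathbf P\big(X_\emptyset\ge c\,\chi_*\,a_h^k/L\big)\to1$ as $h\downarrow0$.
\end{lemma}

\begin{proof}
In $X_\emptyset$, replace $\chi(x_0)$ by the indicator of
$\{|x_0-Y_{j_0h}|\le1\}$. Write the result as $X'=\sum_{j_0}V_{j_0}$. All terms
are non-negative, so $X_\emptyset\ge\chi_*X'$.

\medskip\noindent$1^\circ$ (\emph{Variance}). The variable $V_j$ depends only on
the increments of $B$ on $[jh,\,jh+kh^\gamma+h]$. Removing the positions
$k,\dots,1$ as in the previous proof gives $\E V_j^2\le h^2L^{Ck}$. At most
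$Ckh^{\gamma-2}$ pairs $(V_j,V_{j'})$ are dependent. Hence
$\operatorname{Var}X'\le h^\gamma L^{Ck}$.

\medskip\noindent$2^\circ$ (\emph{Mean}). Fix a chain and write
$x_i=Y_{j_ih}+u_i$. Then $x_i-x_{i-1}=G_i+e_i$, where
\[
G_i:=Y_{j_ih}-Y_{(j_{i-1}+1)h},\qquad
e_i:=u_i-u_{i-1}+Y_{(j_{i-1}+1)h}-Y_{j_{i-1}h}.
\]
The $G_i$ are independent centered Gaussian vectors, and they are independent of
the increments on the blocks $j_0,\dots,j_k$. Averaging over $G_i$ turns the
$i$-th kernel into
\[
p_{\kappa t_i+D(t_i-h)}(e_i)\ \ge\
\frac{\exp(-|e_i|^2/2\kappa t_i)}{2\pi(D+\kappa)t_i}\,.
\]
Averaging over the $k+1$ blocks gives the factor $w_h^{k+1}$ times an integral
with respect to a probability measure. By Lemma \ref{L.short}(a), $|u_0|^2$ and
all $|e_i|^2$ have mean at most $Ch$ under this measure. Moreover,
\[
\mathbf 1_{\{|u_0|\le1\}}\prod_{i=1}^k\ee^{-|e_i|^2/2\kappa t_i}\ \ge\
1-|u_0|^2-\sum_{i=1}^k\frac{|e_i|^2}{2\kappa h^{1-\gamma}}\,,
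\]
and the right hand side has mean at least $1-Ckh^\gamma\ge\frac12$. Summing over
all chains,
\[
\E X'\ \ge\ \frac{T}{4h}\,w_h\,a_h^k\ \ge\ c\,a_h^k/L .
\]

\noindent$3^\circ$ (\emph{Conclusion}). We have
\begin{equation}\label{sizes}
a_h^k/L=\ee^{O((\log L)^2)},\qquad
h^\gamma L^{Ck}=\ee^{-\gamma L+O((\log L)^3)} .
\end{equation}
So Chebyshev's inequality applies to $X'$.
\end{proof}

\subsection{Singularity}

Laws of $Z$ and $Z^Y$ are understood on the product $\sigma$-field generated by
the measures with indices $0\le s<t\le T$.

\begin{prop}[\textbf{Detection}]\label{P.sing}
If $D\ne1$, the laws of $Z$ and $Z^Y$ are mutually singular.
\end{prop}

\begin{proof}
Put $z_h:=a_h^k/L^2$. By \eqref{gap}, \eqref{ab} and the choice of $k$,
\[
\frac{b_h^k/L}{z_h^2}=L^3\,(b_h/a_h^2)^k\ \longrightarrow\ 0 .
\]
By \eqref{sizes}, also $h^\gamma L^{Ck}/z_h^2\to0$. Hence \eqref{null} gives
$\mathbf P(X(Z)>z_h)\to0$, whereas Lemmas \ref{L.fluct} and \ref{L.signal} give
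$\mathbf P(X(Z^Y)>z_h)\to1$. The two laws are thus at total variation distance
one.
\end{proof}

\section{The Cameron--Martin theorem}\label{S.CM}

We turn to the case $D=1$, in which $Y=B$. The source can then be produced by a
change of measure whose density stays bounded in $L^2$. This gives the
size-biasing formula and completes the dichotomy. In the last subsection we show
that the formula determines the flow.

\subsection{Size-biasing}

Let $0=r_0<\dots<r_m=T$ and $\boldsymbol\varphi=(\varphi_0,\dots,\varphi_m)$ with
$\varphi_i\in C_c$. The unnormalized polymer measure of the smoothed equation has
the finite-dimensional marginals
\[
Z^\eps[\boldsymbol\varphi]:=\int\dd x\ \mathrm E_{0,x}
\Big[M^\eps_{0,T}(\omega)\prod_{i=0}^m\varphi_i(\omega_{r_i})\Big].
\]
For a flow $Z$, let $I_\eta(Z)$ be the integral of
\[
\varphi_0(x_1)\prod_{i=1}^{m-1}\varphi_i(y_i)k_\eta(y_i,x_{i+1})\ \varphi_m(y_m)
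\]
against $\prod_{i=1}^mZ_{r_{i-1},r_i}(\dd x_i,\dd y_i)$.

Expand $\E(Z^\eps[\boldsymbol\varphi]-I_\eta(Z^\eps))^2$ as in Lemma
\ref{L.trot}. After $\eps\downarrow0$, the three terms differ only by factors
$k_\eta$, so the expression tends to $0$ when afterwards $\eta\downarrow0$. As in
step $1^\circ$ of the proof of Theorem \ref{T.ex}, the limit
$Z[\boldsymbol\varphi]:=\lim_{\eta\downarrow0}I_\eta(Z)$ exists in $L^2$, and
$(Z^\eps,Z^\eps[\boldsymbol\varphi])$ converges in law to
$(Z,Z[\boldsymbol\varphi])$. Such multi-time partition functions define the
continuum polymer measure of Clark and Mian \cite{CM}. For $m=1$ we simply have
$Z[\boldsymbol\varphi]=Z_{0,T}(\varphi_0,\varphi_1)$.

\begin{theorem}[\textbf{Size-biasing formula}]\label{T.palm}
Let $D=1$ and $\alpha=\theta$. For every bounded measurable function $F$ of the
flow on $[0,T]$,
\begin{equation}\label{palm}
\E\big[Z[\boldsymbol\varphi]\,F(Z)\big]
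=\E\Big[\frac{1}{p_1(B_0)}\prod_{i=0}^m\varphi_i(B_{r_i})\;F(Z^B)\Big].
\end{equation}
\end{theorem}

The factor $1/p_1(B_0)$ means that $B$ starts from Lebesgue measure.

\begin{proof}
Fix a path $\omega$. By the classical Cameron--Martin formula, weighting the law
of $\xi$ by $M^\eps_{0,T}(\omega)$ adds $\sqrt\beta\,R_\eps(x-\omega_t)$ to
$\xi_\eps(t,x)$. In \eqref{FK} this creates the potential
$\beta R_\eps(x-\omega_t)$, that is, a source with $U=R$, $\delta=\eps$ and
$g_\delta=\beta_\eps(\theta)$. Integrating over $\omega$ gives \eqref{palm} with
$Z^\eps$ and $Z^{\eps,\eps}$ in place of $Z$ and $Z^B$.

Let $F$ be a bounded continuous function of finitely many measures. The variables
$Z^\eps[\boldsymbol\varphi]$ are bounded in $L^2$, so the left hand side
converges. The right hand side converges by Theorem \ref{T.ex}(a). Such functions
$F$ determine finite signed measures on the product $\sigma$-field.
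\end{proof}

\subsection{Equivalence or singularity}

\begin{theorem}[\textbf{Dichotomy}]\label{T.dich}
For all $\alpha,\theta\in\R$ and $T>0$, the laws of $Z^Y$ and $Z$ on $[0,T]$ are
equivalent if $D=1$, and mutually singular if $D\ne1$.
\end{theorem}

\begin{proof}
By Proposition \ref{P.sing} we may assume $D=1$. Put
$\beta':=\beta_\eps(2\alpha-\theta)$, and define $\widehat Z^\eps$ by \eqref{FK}
with the same noise $\xi$, but with $\beta'$ in place of $\beta$. The coupling
$g_\eps:=\sqrt{\beta\beta'}$ is $(2,R,\alpha)$-critical. Use it, with $U=R$, to
define $Z^{\eps,\eps}$. For non-zero $\varphi,\psi\in C_c^+$, the classical
Cameron--Martin formula now gives
\[
\E\big[\varphi(B_0)\psi(B_T)F(Z^{\eps,\eps})\big]
=\E\big[\widehat Z^\eps_{0,T}(\varphi p_1,\psi)\,F(Z^\eps)\big].
\]
The weight on the right is bounded in $L^2$. Along a subsequence it converges in
law, jointly with $Z^\eps$, to a variable $H$. By Theorem \ref{T.known}(a) and
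(c), applied with the parameter $2\alpha-\theta$, we have $H>0$ a.s. As before,
\[
\E\big[\varphi(B_0)\psi(B_T)F(Z^B)\big]=\E\big[H\,F(Z)\big]
\]
for all bounded measurable $F$. So the measure defined by the left hand side has
the same null sets as the law of $Z$. Finally let $\varphi$ and $\psi$ increase
to $1$.
\end{proof}

\subsection{Characterization of the flow}

The products \eqref{J} make sense for every flow. Hence it can be asked of any
flow whether size-biasing inserts a point source. In the following, $J_\iota$ is
formed on the interval $[s,t]$ with $W_\delta=\beta_\delta(\theta)R_\delta$.

\begin{theorem}[\textbf{Characterization}]\label{T.char}
Let $\widetilde Z$ be a flow with
$\E\widetilde Z_{s,t}(\dd x,\dd y)=p_{t-s}(x-y)\,\dd x\,\dd y$. Then
$\widetilde Z$ is the stochastic heat flow with parameter $\theta$ if and only if
\begin{multline}\label{CM}
\E\Big[\widetilde Z_{s,t}(\varphi_0,\psi_0)\,
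\Phi\big((\widetilde Z_{s,t}(\varphi_i,\psi_i))_{i=1}^n\big)\Big]\\
=\Lim\int\dd x\,\varphi_0(x)\,\mathrm E_{s,x}\Big[\psi_0(\omega_t)\,
\E\,\Phi\big((J_\iota(\widetilde Z,\omega;\varphi_i,\psi_i))_{i=1}^n\big)\Big]
\end{multline}
for all $s<t$, $n\ge1$, $\varphi_i,\psi_i\in C_c^+$, and bounded continuous
$\Phi:\R_+^n\to\R$.
\end{theorem}

\begin{proof}
The flow $Z$ is stationary in time. It therefore satisfies \eqref{CM}, by Theorem
\ref{T.palm} with $m=1$ and Theorem \ref{T.ex}(b).

Conversely, assume \eqref{CM}. Let $\widetilde Q^n_{s,t}$ and $Q^n_{s,t}$ be the
$n$-th moment measures of $\widetilde Z_{s,t}$ and $Z_{s,t}$. Abbreviate
\[
\Theta^n_\iota(\widetilde Z):=\int\dd x\,\varphi_0(x)\,\mathrm E_{s,x}
\Big[\psi_0(\omega_t)\,\E\prod_{i=1}^n
J_\iota(\widetilde Z,\omega;\varphi_i,\psi_i)\Big].
\]
By independence of increments, this is the integral of a non-negative function
against $\bigotimes_j\widetilde Q^n_{t_{j-1},t_j}$, and the function does not
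depend on the flow. By \eqref{Jmom} and \eqref{key},
\begin{equation}\label{step}
\Lim\Theta^n_\iota(Z)=Q^{n+1}_{s,t}(f),\qquad
f:=\bigotimes_{i=0}^n(\varphi_i\otimes\psi_i).
\end{equation}

\noindent$1^\circ$ (\emph{Domination}). We claim that
$\widetilde Q^n_{s,t}\le Q^n_{s,t}$ for all $n$ and all $s<t$. For $n=1$ this is
assumed. If it holds for $n$, then
$\Theta^n_\iota(\widetilde Z)\le\Theta^n_\iota(Z)$. Apply \eqref{CM} with
$\Phi_A(z):=A\wedge\prod_iz_i$, use \eqref{step}, and let $A\uparrow\infty$. This
gives $\widetilde Q^{n+1}_{s,t}(f)\le Q^{n+1}_{s,t}(f)$. In particular,
$\widetilde Q^{n+1}_{s,t}$ is locally finite.

Every non-negative continuous function with compact support is a uniform limit of
sums of such products $f$, with supports in a fixed compact set. So the claim
holds for $n+1$.

\medskip\noindent$2^\circ$ (\emph{Equality}). Suppose that $\widetilde Q^n=Q^n$
on all intervals, so that $\Theta^n_\iota(\widetilde Z)=\Theta^n_\iota(Z)$. We
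have
\[
0\le\prod_iz_i-\Phi_A(z)\le A^{-1}\prod_iz_i^2 .
\]
Apply step $1^\circ$ and \eqref{step} with $2n$ factors to the last product. It
follows that the right hand side of \eqref{CM} with $\Phi=\Phi_A$ differs from
$Q^{n+1}_{s,t}(f)$ by at most $C/A$. Letting $A\uparrow\infty$, we obtain
$\widetilde Q^{n+1}=Q^{n+1}$.

By induction, all moment measures of $\widetilde Z$ and $Z$ agree. Theorem
\ref{T.known}(b) now identifies the law of $\widetilde Z$.
\end{proof}

\end{document}
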